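\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The range of Wiener's Lemma for discrete groups]{The range of Wiener's Lemma for discrete groups:\\
\Small{Growth, unitary representations and expansive algebraic actions}}
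\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
G\"oll, Schmidt and Verbitskiy showed that invertibility in the convolution algebra $\ell^1$ of the discrete Heisenberg group can be tested on irreducible unitary representations. We prove that such a test is valid for all finitely supported elements of $\ell^1(\Gamma,\C)$ if and only if every finitely generated subgroup of $\Gamma$ has subexponential growth. This characterises the quasi-Hermitian discrete groups. In every group of exponential growth rate $v$, the $\ell^1$-spectral radius of an element supported in the ball of radius $L$ can exceed its $C^\ast$-norm by a factor $e^{vL/2+o(L)}$, and the exponent is optimal.

For elements of infinite support we prove Wiener's Lemma with coefficients in an arbitrary unital $C^\ast$-algebra for all FC-hypercentral groups. By a theorem of Omland this class cannot be enlarged.

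Finally, we construct non-expansive principal algebraic actions which no unitary representation detects. They exist for every non-amenable group, and for every direct product of two infinite finitely generated groups which has exponential growth.
\end{abstract}

\section{Motivation}\label{s:intro}

Let $\Gamma$ be a countable discrete group. An element $f$ of the integer group ring $\Z[\Gamma]$ determines a compact abelian group $X_f$, the Pontryagin dual of $\Z[\Gamma]/\Z[\Gamma]f$, and an action $\alpha_f$ of $\Gamma$ on $X_f$ by automorphisms. This \textit{principal action} is \textit{expansive} if some neighbourhood of $0\in X_f$ contains no orbit other than $\{0\}$. Deninger and Schmidt \cite[Theorem 3.2]{DS} proved that $\alpha_f$ is expansive precisely when $f$ is invertible in $\ell^1(\Gamma,\R)$, or equivalently in $\ell^1(\Gamma,\C)$.

For the discrete Heisenberg group $\h$, G\"oll, Schmidt and Verbitskiy \cite[Theorem 3.8]{GSV} reduced this condition to a question about operators on Hilbert spaces: $f\in\ell^1(\h,\C)$ is invertible if and only if $\pi(f)$ is invertible for all $\pi$ in an explicit family of irreducible unitary representations. They obtained a similar result for nilpotent groups. We ask for which groups a criterion of this kind can hold. Enlarging the family only makes the test more reliable, so the statement to be examined is
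\begin{equation}\label{W}\tag{W}
f\text{ is invertible in }\ell^1(\Gamma,\C)\iff \pi(f)\text{ is invertible for every irreducible unitary }\pi .
\end{equation}

Omland \cite{Omland} recently showed that \eqref{W} holds for all $f\in\ell^1(\Gamma,\C)$ exactly when $\Gamma$ is FC-hypercentral. His counterexamples are infinite series. They leave open the case of finitely supported $f$, which is the one that occurs in dynamics. Our main result settles it: \emph{\eqref{W} holds for all $f\in\C[\Gamma]$ if and only if every finitely generated subgroup of $\Gamma$ has subexponential growth.} The sufficiency of this condition is classical. The new part is its necessity, which we prove in a sharp quantitative form.

\subsection{Outline of the article}
Section \ref{s:review} fixes notation and describes earlier work. The main result, Theorem \ref{t:main}, and its quantitative version, Theorem \ref{t:sharp}, are stated in Section \ref{s:statement} and proved in Section \ref{s:proof}.

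Section \ref{s:operator} deals with infinite supports. There we extend the Wiener Lemma of \cite{GSV}, and the positive half of Omland's theorem, to operator coefficients. It follows that every symmetric discrete group is rigidly symmetric.

In Section \ref{s:dynamics} we return to principal actions, for which the coefficients must be integers. We show that \eqref{W} fails in $\Z[\Gamma]$ for all non-amenable groups and for a large class of amenable groups of exponential growth. We do not prove this for \emph{every} group of exponential growth. Section \ref{s:examples} gives examples and states the remaining question.

\section{Invertibility in group algebras and growth: A review}\label{s:review}

\subsection{Representation theory}
Elements of $\ell^1(\Gamma,\C)$ are written as sums $f=\sum_\gamma f_\gamma\gamma$. The norm of the full group $C^\ast$-algebra $C^\ast(\Gamma)$ is $\|f\|_\ast=\sup_\pi\|\pi(f)\|$, where $\pi$ runs through the unitary representations of $\Gamma$. The right-hand side of \eqref{W} is equivalent to invertibility in $C^\ast(\Gamma)$. The same holds if $\pi$ is restricted to any family whose kernels exhaust the primitive ideals of $C^\ast(\Gamma)$, see \cite[Section 5]{GSV}. So whenever \eqref{W} holds, it holds for all such families.

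\begin{definition}
An element of $\ell^1(\Gamma,\C)$ is \textit{exceptional} if it is invertible in $C^\ast(\Gamma)$ but not in $\ell^1(\Gamma,\C)$, that is, if it violates \eqref{W}.
\end{definition}

For $1\le p\le\infty$ we denote by $\|f\|_{p\to p}$, $\sigma_p(f)$ and $r_p(f)$ the norm, the spectrum and the spectral radius of left convolution by $f$ on $\ell^p(\Gamma,\C)$. For $p=1$ these agree with the corresponding quantities in the algebra $\ell^1(\Gamma,\C)$. We have $\|f\|_2\le\|f\|_{2\to2}\le\|f\|_\ast\le\|f\|_1$.

If $f$ is supported in a subgroup $\Delta$, then $\ell^p(\Gamma,\C)$ splits into copies of $\ell^p(\Delta,\C)$, so $\sigma_p(f)$ is the same for $\Delta$ and for $\Gamma$. In particular, an exceptional element for $\Delta$ is exceptional for $\Gamma$.

\subsection{Growth}
Suppose that $\Gamma$ is generated by a finite symmetric set. Let $B_L$ and $S_L$ be the ball and the sphere of radius $L$ around the identity $e$ in the word metric, and let
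\[
v=\lim_{L\to\infty}\frac1L\log|B_L|
\]
be the \textit{growth rate}. The growth is \textit{exponential} if $v>0$ and \textit{subexponential} otherwise. If $v>0$, then
\begin{equation}\label{e:spheres}
|S_L|\ge e^{vL}\qquad\text{for all }L\ge1 .
\end{equation}
Indeed, $|S_{L+L'}|\le|S_L|\,|S_{L'}|$, so a single violation of \eqref{e:spheres} would force the balls to grow at a rate smaller than $v$.

\subsection{Symmetric and quasi-Hermitian group algebras}
The validity of \eqref{W} on all of $\ell^1(\Gamma,\C)$ is equivalent to the \textit{symmetry} of this algebra, which means that every $f^\ast f$ has non-negative spectrum. Hulanicki \cite{Hul70} proved symmetry for nilpotent groups. Recall that the upper FC-central series of $\Gamma$ is defined by $Z_0=\{e\}$, by letting $Z_{\alpha+1}/Z_\alpha$ consist of the elements of $\Gamma/Z_\alpha$ with finite conjugacy class, and by taking unions at limit ordinals. The group is \textit{FC-hypercentral} if $Z_\alpha=\Gamma$ for some $\alpha$.

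\begin{theorem}[\cite{Omland}]\label{t:omland}
The algebra $\ell^1(\Gamma,\C)$ is symmetric if and only if $\Gamma$ is FC-hypercentral.
\end{theorem}

The group $\Gamma$ is \textit{quasi-Hermitian} if $\sigma_1(h)\subseteq\R$ for every self-adjoint $h\in\C[\Gamma]$. By \cite{SW} this is equivalent to the equality $\sigma_1(f)=\sigma_2(f)$ for all $f\in\C[\Gamma]$. A counting argument of Hulanicki \cite{Hul66,Hul72} shows that groups of subexponential growth are quasi-Hermitian, see also \cite{Nica}. In the other direction, $\Gamma$ was known not to be quasi-Hermitian in the following cases.
\begin{itemize}
\item $\Gamma$ contains a free subsemigroup on two generators (Jenkins \cite{Jenkins}, see also \cite{Nica,SW}). In this case there are exceptional elements in $\Z[\Gamma]$, see Li \cite[Example A.1]{Li}.
\item Some finite symmetric set $S$ with $|S|\ge2$ satisfies $\lim_k|S^k|^{1/k}>|S|/2$ (Palma \cite{Palma}, building on \cite{FRW}).
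\item $\Gamma$ is not amenable (Samei and Wiersma \cite{SW}).
\end{itemize}
Samei and Wiersma deduced that quasi-Hermitian elementary amenable groups are those of subexponential growth. They also asked whether their theorem has an analogue for the algebras $\mathrm{PF}^\ast_p(\Gamma)$ of convolution operators on $\ell^p$, $p\ne2$, and proved this for groups with rapid decay or the Kunze--Stein property.

\section{Growth and a Wiener Lemma}\label{s:statement}

\begin{theorem}\label{t:main}
For a countable group $\Gamma$ the following are equivalent.
\begin{enumerate}
\item Every finitely generated subgroup of $\Gamma$ has subexponential growth.
\item An element $f\in\C[\Gamma]$ is invertible in $\ell^1(\Gamma,\C)$ if and only if $\pi(f)$ is invertible for every irreducible unitary representation $\pi$ of $\Gamma$.
\item The same holds for all $f\in\R[\Gamma]$.
\item For some (equivalently, every) $p\in[1,\infty]\smallsetminus\{2\}$, every self-adjoint $h\in\R[\Gamma]$ satisfies $\sigma_p(h)\subseteq\R$.
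\end{enumerate}
\end{theorem}

Since (2) implies that $\Gamma$ is quasi-Hermitian, which in turn implies (4), the quasi-Hermitian discrete groups are exactly those satisfying (1). The spectrum of $h$ in $\mathrm{PF}_p^\ast(\Gamma)$ contains $\sigma_p(h)$. Hence, for $p\neq2$, this algebra is not quasi-Hermitian for any non-amenable discrete group. This answers the question of \cite{SW} in the discrete case.

The growth rate also measures exactly how badly \eqref{W} fails.

\begin{theorem}\label{t:sharp}
Let $\Gamma$ be finitely generated, with growth rate $v$.
\begin{enumerate}
\item If $f\in\C[\Gamma]$ is supported in $B_L$ and $1\le p\le2$, then $r_p(f)\le e^{(1/p-1/2)vL}\,r_2(f)$.
\item Let $v>0$ and $\eps>0$. For every sufficiently large $L$ there is a self-adjoint $h\in\R[\Gamma]$, supported in $B_L$ and with algebraic integers as coefficients, such that
\[
\|h\|_\ast\le e^{(v/2+\eps)L}\qquad\text{and}\qquad r_p(h)\ge e^{(v/p-\eps)L}\quad\text{for all }p\in[1,2].
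\]
\end{enumerate}
Consequently, for $1\le p\le 2$,
\[
\lim_{L\to\infty}\frac1L\log\ \sup\biggl\{\frac{r_p(f)}{\|f\|_\ast}\,:\,0\ne f\in\C[\Gamma],\ \supp f\subseteq B_L\biggr\}=\Bigl(\frac1p-\frac12\Bigr)v .
\]
\end{theorem}

Part (1) is Hulanicki's estimate. For $p=1$ it says that $1-f$ is invertible in $\ell^1(\Gamma,\C)$ as soon as $\supp f\subseteq B_L$ and $\|f\|_\ast<e^{-vL/2}$. By part (2), there is no group in which the exponent $v/2$ can be lowered.

\section{Wiener's Lemma and growth: A proof}\label{s:proof}

We need an element whose coefficients cancel strongly in every unitary representation, while the coefficients of its powers hardly cancel at all. The first property comes from a Walsh matrix, in the manner of the Rudin--Shapiro polynomials. The second comes from arithmetic. Our coefficients are algebraic integers, and a Galois conjugate of our element has positive coefficients. Hence no coefficient of a power can vanish, and Liouville's norm argument turns this into a lower bound. As in \cite{FRW,Palma}, we only use the coefficients on the outermost sphere.

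In the next two subsections $\Gamma$ is finitely generated and $v>0$.

\subsection{A family of test elements}
For $x\in\C$ put
\[
t(x)=\begin{pmatrix}1&1\\1&x\end{pmatrix},\qquad\beta(x)=\log_2\|t(x)\| .
\]
The function $\beta$ is continuous and non-negative, with $\beta(-1)=\frac12$ and $\beta(1)=1$. For $s>0$,
\begin{equation}\label{e:t}
\|t(s)\|=\tfrac12\Bigl(1+s+\sqrt{(s-1)^2+4}\Bigr).
\end{equation}

Let $R\ge1$ and $m\ge2$ be integers, and put $L=mR$. Let $n=2^\ell$ be the least power of $2$ with $n\ge|B_R|$, so that
\begin{equation}\label{e:n}
\frac{\log n}{R}\longrightarrow v\qquad(R\to\infty).
\end{equation}
Fix a surjection $a\mapsto g_a$ from $\{0,1\}^\ell$ onto $B_R$, and write $a\cdot b=\sum_ia_ib_i\in\Z$. With an indeterminate $X$ we define
\begin{equation}\label{e:F}
F=\sum_{a_1,\dots,a_m\in\{0,1\}^\ell}X^{a_1\cdot a_2+a_2\cdot a_3+\dots+a_{m-1}\cdot a_m}\bigl(g_{a_1}\cdots g_{a_m}+(g_{a_1}\cdots g_{a_m})^{-1}\bigr)\ \in\ \Z[X][\Gamma].
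\end{equation}
For $x\in\C$ the specialisation $F(x)\in\C[\Gamma]$ is supported in $B_L$. If $x$ is real, then $F(x)$ is self-adjoint and belongs to $\R[\Gamma]$.

\begin{lemma}\label{l:upper}
For every $x\in\C$,
\[
\|F(x)\|_\ast\le2n^{1+(m-1)\beta(x)}\qquad\text{and}\qquad\|F(x)\|_1\le2n^{1+(m-1)\beta(|x|)} .
\]
\end{lemma}

\begin{proof}
The $n\times n$ matrix $T=(x^{a\cdot b})_{a,b}$ equals $t(x)^{\otimes\ell}$, so $\|T\|=n^{\beta(x)}$. Let $\pi$ be a unitary representation on $\mathcal H$. Let $D$ be the diagonal unitary on $\mathcal H^n$ with entries $\pi(g_a)$, and let $J\colon\mathcal H\to\mathcal H^n$ be the diagonal embedding, of norm $\sqrt n$. The terms $g_{a_1}\cdots g_{a_m}$ in \eqref{e:F} contribute $J^\ast D(TD)^{m-1}J$ to $\pi(F(x))$. This operator has norm at most $n\|T\|^{m-1}$. Since $T$ is symmetric, the inverted terms contribute the same expression with $D^{-1}$ in place of $D$. This proves the first bound. The second follows, because $\|F(x)\|_1$ is at most the value of $F(|x|)$ in the trivial representation.
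\end{proof}

\subsection{A lower bound from Galois conjugates}
Let $j\ge2$ be a power of $2$, and put
\[
\Pi(X)=X^{2j}-2X^j-1 .
\]
We have $\Pi(X+1)\equiv X^{2j}\pmod2$ and $\Pi(1)=-2$, so $\Pi$ is irreducible by Eisenstein's criterion. Let $\tau=1+\sqrt2$. Of the $2j$ roots of $\Pi$, half have modulus $\tau^{1/j}$ and half have modulus $\tau^{-1/j}$. Among them are the positive number $\tau^{1/j}$ and
\[
\xi=-\tau^{1/j} .
\]
For $k\ge1$ and $x\in\C$ let
\[
N_k(x)=\sum_{\gamma\in S_{kL}}\bigl|(F(x)^k)_\gamma\bigr| .
\]

\begin{lemma}\label{l:norm}
For every $k\ge1$ we have $\prod_{\Pi(x)=0}N_k(x)\ge|S_{kL}|^{2j}$.
\end{lemma}

\begin{proof}
Every $\gamma\in S_{kL}$ is a product of $km$ elements of $B_R$. Hence the coefficient $P_\gamma\in\Z[X]$ of $F^k$ at $\gamma$ is a non-zero polynomial with non-negative coefficients. It does not vanish at $\tau^{1/j}$, and so, by irreducibility, it vanishes at no root of $\Pi$. As $\Pi$ is monic, $\prod_{\Pi(x)=0}P_\gamma(x)$ is a non-zero integer. The inequality of arithmetic and geometric means now gives
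\[
\prod_{\Pi(x)=0}\frac{N_k(x)}{|S_{kL}|}\ \ge\ \prod_{\gamma\in S_{kL}}\Bigl|\prod_{\Pi(x)=0}P_\gamma(x)\Bigr|^{1/|S_{kL}|}\ \ge\ 1 .\qedhere
\]
\end{proof}

\begin{proposition}\label{p:key}
Let $\eps>0$. One can choose $m$, $j$ and $\delta>0$ such that, for all sufficiently large $R$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|F(x)\|_\ast\le e^{(v/2+\eps)L}$ whenever $|x-\xi|\le\delta$;
\item $N_k(\xi)\ge e^{(v-\eps)kL}$ for every $k\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\beta(-1)=\frac12$, we can choose $m$ and $\delta$ with
\begin{equation}\label{e:choice}
v\Bigl(\frac1m+\max_{|x+1|\le2\delta}\beta(x)\Bigr)<\frac v2+\eps .
\end{equation}
By \eqref{e:t}, the function $u\mapsto\beta(e^u)+\beta(e^{-u})-2$ is smooth and even, and it vanishes at $0$. Therefore
\[
\eta_j\coloneqq\sum_{\Pi(x)=0}\bigl(\beta(|x|)-1\bigr)=j\bigl(\beta(\tau^{1/j})+\beta(\tau^{-1/j})-2\bigr)=O(1/j).
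\]
Fix $j$ so large that $v|\eta_j|<\eps$ and $|\xi+1|\le\delta$. Then (i) follows, for large $R$, from Lemma \ref{l:upper}, \eqref{e:n} and \eqref{e:choice}.

We have $\beta(|\xi|)\ge1$, so the sum of $\beta(|x|)$ over the other roots is at most $2j-1+\eta_j$. By Lemma \ref{l:upper},
\[
\prod_{\Pi(x)=0,\ x\ne\xi}\|F(x)\|_1\le2^{2j}\,n^{m(2j-1+|\eta_j|)} .
\]
Combining this with $N_k(x)\le\|F(x)\|_1^k$, Lemma \ref{l:norm} and \eqref{e:spheres}, we obtain
\[
\frac{\log N_k(\xi)}{kL}\ \ge\ 2jv-\frac{2j\log2}{L}-\bigl(2j-1+|\eta_j|\bigr)\frac{\log n}{R}.
\]
The right-hand side does not depend on $k$. As $R\to\infty$ it tends to $v-v|\eta_j|>v-\eps$. This proves (ii).
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Let $\supp f\subseteq B_L$ and $1\le p\le2$. By H\"older's inequality,
\[
\|f^k\|_1\le|B_{kL}|^{1-1/p}\|f^k\|_p\le|B_{kL}|^{1-1/p}\|f^k\|_{p\to p},
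\]
and hence
\begin{equation}\label{e:holder}
r_1(f)\le e^{(1-1/p)vL}\,r_p(f).
\end{equation}
The Riesz--Thorin theorem, applied to the powers of $f$, gives $r_p(f)\le r_1(f)^{2/p-1}r_2(f)^{2-2/p}$. Together with the case $p=2$ of \eqref{e:holder}, this proves (1).

Let $h=F(\xi)$ be as in Proposition \ref{p:key}. Then $\|h\|_\ast\le e^{(v/2+\eps)L}$ and $r_1(h)\ge e^{(v-\eps)L}$, so $r_p(h)\ge e^{(v/p-\eps)L}$ by \eqref{e:holder}. This proves (2) for large multiples $L$ of $m$. For other $L$ we use $\eps/2$ in place of $\eps$ and round $L$ down to a multiple of $m$. The limit formula follows from (1) and (2) if $v>0$, and from (1) and the element $f=1$ if $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(1)$\Rightarrow$(2). Let $f\in\C[\Gamma]$ be invertible in $C^\ast(\Gamma)$. Then $a=1-f^\ast f/\|f\|_\ast^2$ satisfies $\|a\|_\ast<1$. Theorem \ref{t:sharp}\,(1), applied to the subgroup generated by $\supp a$, gives $r_1(a)\le r_2(a)<1$. So $f^\ast f$ is invertible in $\ell^1(\Gamma,\C)$, and $f^{-1}=(f^\ast f)^{-1}f^\ast$ lies in $\ell^1(\Gamma,\C)$.

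(2)$\Rightarrow$(3) is trivial.

(3)$\Rightarrow$(4), for every $p$. If $\zeta\notin\R$, then $(h-\zeta)(h-\bar\zeta)\in\R[\Gamma]$ is invertible in $C^\ast(\Gamma)$, hence in $\ell^1(\Gamma,\C)$. The two factors commute, so $\zeta\notin\sigma_p(h)$.

(4), for some $p$, implies (1). Here we use the interpolation idea of \cite{SW}. Suppose that (1) fails. Passing to a subgroup, we may assume that $\Gamma$ is finitely generated with $v>0$. For self-adjoint $h\in\R[\Gamma]$, duality shows that $\sigma_p(h)$ does not change when $p$ is replaced by the conjugate exponent. So we may assume $1\le p<2$.

Fix $q\in(p,2)$. By Theorem \ref{t:sharp}\,(2) there is a self-adjoint $h\in\R[\Gamma]$ with $r_q(h)>r_2(h)$. Choose $a+ib\in\sigma_q(h)$ of modulus $r_q(h)$, with $a,b\in\R$, and put
\[
u=\exp\bigl(-(h-a)^2\bigr)\in\ell^1(\Gamma,\C).
\]
The spectral mapping theorem gives $r_q(u)\ge e^{b^2}$ and $r_2(u)=e^{-d^2}$, where $d$ is the distance from $a$ to $\sigma_2(h)$. It also gives $r_p(u)\le1$, because $\sigma_p(h)\subseteq\R$. By the Riesz--Thorin theorem there is $\theta\in(0,1)$ with
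\[
e^{b^2}\le r_q(u)\le r_p(u)^{1-\theta}r_2(u)^\theta\le e^{-\theta d^2}.
\]
Thus $b=d=0$, so $a+ib\in\sigma_2(h)$. This contradicts $r_q(h)>r_2(h)$.
\end{proof}

\section{Infinite supports and operator coefficients}\label{s:operator}

Let $\mathcal B\subseteq\mathcal B(\mathcal H)$ be a unital $C^\ast$-algebra, and let $\ell^1(\Gamma,\mathcal B)$ be the convolution algebra of summable maps $\Gamma\to\mathcal B$. With $\lambda$ the left regular representation, put
\[
\lambda(f)=\sum_\gamma f_\gamma\otimes\lambda(\gamma)\in\mathcal B\bigl(\mathcal H\otimes\ell^2(\Gamma,\C)\bigr).
\]
Then $\|f_\gamma\|\le\|\lambda(f)\|\le\|f\|_1$ for every $\gamma$.

\begin{theorem}\label{t:operator}
Let $\Gamma$ be FC-hypercentral and let $\mathcal B$ be a unital $C^\ast$-algebra. Then $f\in\ell^1(\Gamma,\mathcal B)$ is invertible if and only if $\lambda(f)$ is invertible.
\end{theorem}

For $\mathcal B=\C$ this is the positive half of Theorem \ref{t:omland}, for which \cite{Omland} outlines a different proof, based on \cite{Ludwig}. The case of nilpotent groups is due to Poguntke \cite{Poguntke}. Our proof extends Hulanicki's counting of supports to random products.

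For a non-empty finite set $A\subseteq\Gamma$ and a non-negative $\mu\in\ell^1(\Gamma,\R)$ put
\[
E_k(A,\mu)=\sum_{g_1,\dots,g_k\in\Gamma}\mu_{g_1}\cdots\mu_{g_k}\,|Ag_1Ag_2\cdots Ag_k| .
\]
This sequence is submultiplicative, so $E(A,\mu)=\lim_kE_k(A,\mu)^{1/k}$ exists.

\begin{lemma}\label{l:FC}
If $\Gamma$ is FC-hypercentral, then $E(A,\mu)\le\|\mu\|_1$ for all $A$ and $\mu$.
\end{lemma}

\begin{proof}
We prove this for all finite $A\subseteq Z_\alpha$ and all $\mu$, by transfinite induction on $\alpha$. The case $\alpha=0$ is trivial. So is the step to a limit ordinal, since $A$ is finite. Let $A\subseteq Z_{\alpha+1}$. By homogeneity we may assume $\|\mu\|_1=1$.

The conjugates of the images of the elements of $A$ in $\Gamma/Z_\alpha$ form a finite set $\bar A$. The group generated by $\bar A$ is finitely generated and has finite conjugacy classes, so its centre has finite index. Hence $|\bar A^m|$ grows at most polynomially in $m$.

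Fix $m$, and let $T\subseteq\Gamma$ map bijectively onto $\bar A^m$. For $\mathbf g=(g_1,\dots,g_m)\in\Gamma^m$ write $A_{\mathbf g}=Ag_1\cdots Ag_m$ and $\mu_{\mathbf g}=\mu_{g_1}\cdots\mu_{g_m}$. Moving the $g_i$ to the right shows that $A_{\mathbf g}\subseteq Z_\alpha\,T\,g_1\cdots g_m$. Choose a finite set $K\subseteq\Gamma^m$ with $\sum_{\mathbf g\notin K}\mu_{\mathbf g}\le|A|^{-m}$, and put
\[
Y_{\mathbf g}=\begin{cases}Tg_1\cdots g_m&\text{if }\mathbf g\in K,\\ A_{\mathbf g}&\text{otherwise.}\end{cases}
\]
Since $K$ is finite, there is a finite set $A'\subseteq Z_\alpha$, containing $e$, with $A_{\mathbf g}\subseteq A'Y_{\mathbf g}$ for all $\mathbf g$. The function $\mu'=\sum_{\mathbf g}\mu_{\mathbf g}1_{Y_{\mathbf g}}$ satisfies $\|\mu'\|_1\le|\bar A^m|+1$. Moreover,
\[
|A_{\mathbf g_1}\cdots A_{\mathbf g_k}|\le\sum_{y_1\in Y_{\mathbf g_1},\dots,\,y_k\in Y_{\mathbf g_k}}|A'y_1\cdots A'y_k| ,
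\]
so $E_{mk}(A,\mu)\le E_k(A',\mu')$. The induction hypothesis gives $E(A,\mu)^m\le|\bar A^m|+1$. Letting $m\to\infty$, we obtain $E(A,\mu)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:operator}]
We claim that every $a\in\ell^1(\Gamma,\mathcal B)$ has spectral radius at most $\|\lambda(a)\|$. Write $a=a'+a''$, where $a'$ has finite support and $\|a''\|_1\le\eps$. Put
\[
A=\{e\}\cup\supp a',\qquad\mu=\|\lambda(a')\|\,e+\sum_\gamma\|a''_\gamma\|\,\gamma .
\]
Expand $a^k$ into products $u_1\cdots u_k$ in which each $u_i$ is either $a'$ or a single term $a''_\gamma\gamma$. Put $g_i=e$ in the first case and $g_i=\gamma$ in the second. Then $\supp u_i\subseteq Ag_i$, and therefore
\[
\|u_1\cdots u_k\|_1\le|Ag_1\cdots Ag_k|\prod_{i=1}^k\|\lambda(u_i)\| .
\]
Summing gives $\|a^k\|_1\le E_k(A,\mu)$. By Lemma \ref{l:FC}, the spectral radius of $a$ is at most $\|\mu\|_1\le\|\lambda(a)\|+2\eps$. This proves the claim.

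If $\lambda(f)$ is invertible, apply the claim to $a=1-f^\ast f/\|\lambda(f)\|^2$. It follows that $f^\ast f$ is invertible in $\ell^1(\Gamma,\mathcal B)$, and $(f^\ast f)^{-1}f^\ast$ is the inverse of $f$. The converse is clear.
\end{proof}

A group is \textit{rigidly symmetric} if $\ell^1(\Gamma,\mathcal B)$ is symmetric for every $C^\ast$-algebra $\mathcal B$. It suffices to consider unital $\mathcal B$. The notion goes back to Leptin and Poguntke \cite{LP}, and it has been asked whether it follows from symmetry, see for instance \cite{Mantoiu}. Theorems \ref{t:omland} and \ref{t:operator} give the answer for discrete groups.

\begin{corollary}
A countable group is rigidly symmetric if and only if $\ell^1(\Gamma,\C)$ is symmetric, if and only if it is FC-hypercentral.
\end{corollary}

\section{An application to algebraic dynamical systems}\label{s:dynamics}

By Theorem \ref{t:main}, unitary representations decide the expansiveness of all principal actions of a group of subexponential growth. For the converse we need exceptional elements with integer, or equivalently rational, coefficients. They cannot simply be obtained by approximation, because non-invertibility is not an open condition.

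\begin{theorem}\label{t:integer}
Suppose that one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Gamma$ is not amenable.
\item Some subgroup of $\Gamma$ has a quotient $\Delta\times\Lambda$, where $\Delta$ and $\Lambda$ are infinite and finitely generated, and $\Delta$ has exponential growth.
\end{enumerate}
Then there is $f\in\Z[\Gamma]$ such that $\pi(f)$ is invertible for every unitary representation $\pi$ of $\Gamma$, but $\alpha_f$ is not expansive.
\end{theorem}

\begin{corollary}
Let $\Gamma$ be a direct product of two infinite finitely generated groups. Then \eqref{W} holds for all $f\in\Z[\Gamma]$ if and only if $\Gamma$ has subexponential growth. In particular, a finitely generated group $\Delta$ has subexponential growth if and only if unitary representations decide the expansiveness of all principal actions of $\Delta\times\Z$.
\end{corollary}

\subsection{Non-amenable groups}
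In this case we find a matrix which is bounded below on $\ell^1$ without being invertible. This \emph{is} an open condition. For groups with free subgroups, convolution operators of this kind were found by Willis, see \cite{Choi}.

We write $|\cdot|_1$ and $|\cdot|_2$ for the usual norms on $\C^n$. Kashin's theorem \cite{Kashin} (see also \cite[Lecture 4]{Ball}) provides a constant $c>0$ and, for every $n$, a real orthogonal $n\times n$ matrix $H$ such that
\begin{equation}\label{e:kashin}
|z|_1+|Hz|_1\ge c\sqrt n\,|z|_2\qquad\text{for all }z\in\C^n .
\end{equation}
(The complex case follows from the real one, at the cost of a factor $\sqrt2$ in $c$.)

Let $\Gamma$ be non-amenable. By Kesten's theorem \cite{Kesten}, the uniform probability measure on some finite symmetric set has norm less than $1$ on $\ell^2(\Gamma,\C)$. Expanding a high power of it, we find $s_1,\dots,s_n\in\Gamma$, not necessarily distinct, with
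\[
\rho\coloneqq\Bigl\|\frac1n\sum_{i=1}^ns_i\Bigr\|_{2\to2}\le\Bigl(\frac c{12}\Bigr)^2 .
\]
Let $D=\operatorname{diag}(s_1,\dots,s_n)$ and $U=HD\in M_n(\R[\Gamma])$. These matrices act by left convolution on $\ell^1(\Gamma,\C^n)$, which we equip with the norm $\|\Phi\|=\sum_\gamma|\Phi(\gamma)|_1$.

\begin{lemma}\label{l:below}
The operator $2-U$ on $\ell^1(\Gamma,\C^n)$ is bounded below and not invertible.
\end{lemma}

\begin{proof}
Let $\Phi\in\ell^1(\Gamma,\C^n)$ and $\Psi=D\Phi$, so that $\Psi_i(s_i\gamma)=\Phi_i(\gamma)$ and $\|\Psi\|=\|\Phi\|$. Put
\[
\varphi(\gamma)=\bigl(|\Phi(\gamma)|_2^2+|\Psi(\gamma)|_2^2\bigr)^{1/2},\qquad\psi(\gamma,i)=\min\{\varphi(\gamma),\varphi(s_i\gamma)\}.
\]
By the definition of $\rho$,
\[
\sum_{\gamma,i}\psi(\gamma,i)\le\sum_{\gamma,i}\sqrt{\varphi(\gamma)\varphi(s_i\gamma)}\le\rho n\|\varphi\|_1 .
\]
Summing only over the pairs with $\Phi_i(\gamma)\ne0$, for which $\psi(\gamma,i)>0$, we also have
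\[
\sum_{\gamma,i}\frac{|\Phi_i(\gamma)|^2}{\psi(\gamma,i)}\le\sum_{\gamma,i}\biggl(\frac{|\Phi_i(\gamma)|^2}{\varphi(\gamma)}+\frac{|\Psi_i(s_i\gamma)|^2}{\varphi(s_i\gamma)}\biggr)=\|\varphi\|_1 .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{e:sparse}
\|\Phi\|\le\sqrt{\rho n}\,\|\varphi\|_1 .
\end{equation}

Now let $1\le|\zeta|\le2$ and $\Xi=(\zeta-U)\Phi=\zeta\Phi-H\Psi$. Since $H$ is orthogonal, $|\Phi(\gamma)|_2\le|\Psi(\gamma)|_2+|\Xi(\gamma)|_1$. Hence $\varphi(\gamma)\le2|\Psi(\gamma)|_2+|\Xi(\gamma)|_1$. By \eqref{e:kashin},
\[
c\sqrt n\,|\Psi(\gamma)|_2\le|\Psi(\gamma)|_1+2|\Phi(\gamma)|_1+|\Xi(\gamma)|_1 .
\]
Summing over $\gamma$ and using \eqref{e:sparse}, we obtain a constant $C$, independent of $\Phi$, with
\[
\|\Phi\|\le\frac{6\sqrt\rho}{c}\|\Phi\|+C\|\Xi\|\le\frac12\|\Phi\|+C\|\Xi\| .
\]
So $\zeta-U$ is bounded below for every $\zeta$ in the annulus $1\le|\zeta|\le2$. Boundary points of the spectrum are approximate eigenvalues, so the annulus does not meet the boundary of the spectrum of $U$.

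On the other hand, $U$ is unitary in $M_n(C^\ast(\Gamma))$, so $\zeta-U$ fails to be invertible there for some $\zeta$ with $|\zeta|=1$. This $\zeta$ lies in the spectrum of $U$ on $\ell^1(\Gamma,\C^n)$, because an inverse operator would commute with right translations and so belong to $M_n(\ell^1(\Gamma,\C))$. The annulus is connected, so it is contained in the spectrum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:integer}\,\textup{(a)}]
Suppose that $\Z[\Gamma]$, and hence $\Q[\Gamma]$, contains no exceptional element. Call $A\in M_k(\ell^1(\Gamma,\R))$ \textit{accretive} if $A+A^\ast$ is positive and invertible in $M_k(C^\ast(\Gamma))$. This is an open condition, and it implies that $A$ is invertible in $M_k(C^\ast(\Gamma))$. We show by induction on $k$ that every accretive $A$ is a limit of invertible elements of $M_k(\ell^1(\Gamma,\R))$.

For $k=1$ this follows from the density of $\Q[\Gamma]$. For $k>1$ write
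\[
A=\begin{pmatrix}a&b\\b'&d\end{pmatrix}
\]
with $a\in\ell^1(\Gamma,\R)$. The entry $a$ is accretive. After a small change of $a$ we may therefore assume that $a$ is invertible in $\ell^1(\Gamma,\R)$ and that $A$ is still accretive. The Schur complement satisfies
\[
d-b'a^{-1}b=V^\ast AV,\qquad V=\begin{pmatrix}-a^{-1}b\\1\end{pmatrix},
\]
and it is accretive because $V^\ast V\ge1$. By induction, a small change of $d$ makes the Schur complement, and hence $A$, invertible.

The matrix $2-U$ is accretive, so it is a limit of invertible matrices. But an operator which is bounded below and is a norm limit of invertible operators is itself invertible. This contradicts Lemma \ref{l:below}.
\end{proof}

\subsection{Direct products}
Here we substitute an element of $\Q[\Lambda]$ for the parameter $X$ of Section \ref{s:proof}. Let $w\in\Z[\Lambda]$ be the sum of the elements of a finite symmetric generating set of $\Lambda$, and let $M=\|w\|_1\ge2$. We need an inequality of Bernstein--Walsh type. It expresses the classical fact that integrality forces the spectrum of $w$ to have logarithmic capacity at least $1$.

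\begin{lemma}\label{l:BW}
Let $\phi$ be holomorphic on the disc $|y|<4M^2$, with $|\phi|\le A$ there. Then, for every integer $d\ge0$,
\[
\max_{|y|\le M}|\phi(y)|\le2(2M)^d\,\|\phi(w)\|_2+3\cdot2^{-d}A .
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the spectral measure of $w$ at the vector $e\in\ell^2(\Lambda,\C)$. It is a probability measure on $[-M,M]$, and $\|\phi(w)\|_2=\|\phi\|_{L^2(\nu)}$. If $P$ is monic of degree $i$, then the coefficient of $P(w)$ at any element of word length $i$ is a positive integer. Such elements exist because $\Lambda$ is infinite. Hence $\|P\|_{L^2(\nu)}\ge1$.

The monic orthogonal polynomials of $\nu$ have their zeros in $[-M,M]$. By the previous bound, the $i$-th orthonormal polynomial is therefore at most $(2M)^i$ in modulus on $|y|\le M$. Expanding in this basis, we see that every polynomial $P$ of degree at most $d$ satisfies
\[
\max_{|y|\le M}|P(y)|\le2(2M)^d\|P\|_{L^2(\nu)} .
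\]
Apply this to the Taylor polynomial of $\phi$ of degree $d$ at $0$. By Cauchy's estimates it differs from $\phi$ by at most $(4M)^{-d}A$ on $|y|\le M$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:integer}\,\textup{(b)}]
We first treat $\Gamma=\Delta\times\Lambda$. Balls, spheres and the growth rate $v$ refer to $\Delta$. Choose $\eps>0$ with
\begin{equation}\label{e:eps}
6\eps\log(2M)<\frac v2-3\eps ,
\end{equation}
and let $m,\Pi,\xi,\delta$ be given by Proposition \ref{p:key} for $\Delta$. Choose a non-constant affine map $y\mapsto x(y)$ with rational coefficients such that $|x(y)-\xi|\le\delta$ for $|y|\le4M^2$, and such that $\xi=x(y_0)$ for some $y_0$ with $|y_0|\le1$. The polynomial $Q(y)=\Pi(x(y))\in\Q[y]$ has a simple zero at $y_0$, and it does not depend on $L$. Put
\[
N=\Bigl\lceil2e^{(v/2+\eps)L}\max_{|y|\le4M^2}|Q(y)|\Bigr\rceil,\qquad\Theta(y)=\frac1N\,Q(y)F(x(y))\in\Q[y][\Delta].
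\]
Fix $L=mR$ so large that Proposition \ref{p:key} applies and
\begin{equation}\label{e:L}
\frac{|Q'(y_0)|}{N}\,e^{(v-\eps)L}\ge e^{(v/2-3\eps)L}.
\end{equation}
Then $\|\Theta(y)\|_\ast\le\frac12$ for $|y|\le4M^2$. The element $w$ is self-adjoint, has norm at most $M$ and commutes with $\Delta$. So evaluation at $w$ defines a $\ast$-homomorphism from $C([-M,M],C^\ast(\Delta))$ to $C^\ast(\Gamma)$, and $\|\Theta(w)\|_\ast\le\frac12$. Hence
\[
f=1-\Theta(w)\in\Q[\Gamma]
\]
is invertible in $C^\ast(\Gamma)$, with inverse $\sum_{i\ge0}\Theta(w)^i$.

Suppose that $f^{-1}\in\ell^1(\Gamma,\C)$. For $\gamma\in\Delta$ let $G_\gamma(y)=\sum_{i\ge0}(\Theta(y)^i)_\gamma$. These series converge uniformly on $|y|\le4M^2$, and $\sum_\gamma|G_\gamma(y)|^2\le4$ there. The restriction of $f^{-1}$ to $\{\gamma\}\times\Lambda$ is $G_\gamma(w)$. For $k\ge1$ put
\[
\phi_k=\sum_{\gamma\in S_{kL}}\operatorname{sgn}\bigl((F(\xi)^k)_\gamma\bigr)\,G_\gamma .
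\]
Then $\|\phi_k(w)\|_2\le\|f^{-1}\|_1$ and $|\phi_k|\le2|B_{kL}|^{1/2}$.

The power $\Theta(y)^i$ vanishes on $S_{kL}$ if $i<k$, and it is divisible by $(y-y_0)^{k+1}$ if $i>k$. So the $k$-th Taylor coefficient of $\phi_k$ at $y_0$ equals $(Q'(y_0)/N)^kN_k(\xi)$. By Proposition \ref{p:key}\,(ii), \eqref{e:L} and Cauchy's estimate on the circle $|y-y_0|=1$,
\[
\max_{|y|\le M}|\phi_k(y)|\ge e^{(v/2-3\eps)kL}.
\]
Now apply Lemma \ref{l:BW} with $d=\lceil6\eps kL\rceil$. Since $6\log2>4$, we get
\[
e^{(v/2-3\eps)kL}\le4M\,(2M)^{6\eps kL}\,\|f^{-1}\|_1+6e^{-4\eps kL}\,|B_{kL}|^{1/2}.
\]
By \eqref{e:eps} this is false for large $k$. Hence $f$ is exceptional.

In the general case let $\Gamma'\subseteq\Gamma$ be a subgroup with quotient $\Delta\times\Lambda$. The kernel of $C^\ast(\Gamma')\to C^\ast(\Delta\times\Lambda)$ is the closed span of the differences $\gamma-\gamma'$ of elements with the same image. So $\Theta(w)$ has a lift $a\in\C[\Gamma']$ with $\|a\|_\ast<1$. Replacing the coefficients of $a$ by their real parts does not increase $\|a\|_\ast$. After a small perturbation by such differences we may thus assume $a\in\Q[\Gamma']$. The element $1-a$ is invertible in $C^\ast(\Gamma')$. It is not invertible in $\ell^1(\Gamma',\C)$, because its image $f$ is not invertible in $\ell^1(\Delta\times\Lambda,\C)$. Clearing denominators completes the proof.
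\end{proof}

\section{Examples}\label{s:examples}

\begin{example}
The Heisenberg group is nilpotent, so Theorem \ref{t:operator} applies to it. The case $\mathcal B=\C$, combined with the description of the primitive ideals of $C^\ast(\h)$ in \cite{GSV}, gives the Wiener Lemma of that article.

The first Grigorchuk group $\mathfrak G$ has intermediate growth \cite{Grig}. It satisfies \eqref{W} for all finitely supported elements. It is not FC-hypercentral, so by Theorem \ref{t:omland} it does not satisfy \eqref{W} for all summable ones.
\end{example}

\begin{example}
Suppose that $a,b\in\Gamma$ generate a free subsemigroup, and let $u=a^2+ab+ba-b^2$. The proof of Lemma \ref{l:upper}, with $\ell=1$, $m=2$ and $x=-1$, gives $\|u\|_\ast\le2\sqrt2<3$. The powers $u^k$ have disjoint supports and $\ell^1$-norm $4^k$. So $\sum_k3^{-k-1}u^k$ is not summable, and $3-u$ is exceptional. This is a variant of \cite[Example A.1]{Li}. In Section \ref{s:proof}, Galois conjugation takes over the role of freeness.
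\end{example}

\begin{example}
The wreath product $\Gamma=(\Z/2\Z)\wr\mathfrak G$ is an amenable torsion group of exponential growth. Neither the theorem of Jenkins nor that of Samei and Wiersma applies to it. By Theorem \ref{t:main} it is not quasi-Hermitian.

The group $\mathfrak G$ contains a product $K\times K$ with $K$ infinite and finitely generated. Summing lamp values along the second factor maps the subgroup $(\Z/2\Z)\wr(K\times K)$ of $\Gamma$ onto $\bigl((\Z/2\Z)\wr K\bigr)\times K$, whose first factor has exponential growth. By Theorem \ref{t:integer}\,(b), $\Gamma$ has a non-expansive principal action which no unitary representation detects.
\end{example}

\begin{remark}
We do not know whether $\Z[\Gamma]$ contains an exceptional element for \emph{every} group of exponential growth. A counterexample would have to be amenable, contain no free subsemigroup on two generators, and fail condition (b) of Theorem \ref{t:integer}.

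Even in such a group the criterion could not hold uniformly. Take an exceptional $f\in\R[\Gamma]$ from Theorem \ref{t:main}, and elements $f_i\in\Q[\Gamma]$ with the same support which converge to $f$. For large $i$ the inverses $f_i^{-1}$ exist and are bounded in $C^\ast(\Gamma)$. But $\|f_i^{-1}\|_1\to\infty$, since otherwise $f$ would be invertible in $\ell^1(\Gamma,\C)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ball} K. Ball, \textit{An elementary introduction to modern convex geometry}, in: Flavors of Geometry, MSRI Publ. 31, Cambridge Univ. Press, 1997, 1--58.

\bibitem{Choi} Y. Choi, \textit{Group representations with empty residual spectrum}, Integral Equations Operator Theory \textbf{67} (2010), 95--107.

\bibitem{DS} C. Deninger and K. Schmidt, \textit{Expansive algebraic actions of discrete residually finite amenable groups and their entropy}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 769--786.

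\bibitem{FRW} J. B. Fountain, R. W. Ramsay and J. H. Williamson, \textit{Functions of measures on compact groups}, Proc. Roy. Irish Acad. Sect. A \textbf{76} (1976), 235--251.

\bibitem{GSV} M. G\"oll, K. Schmidt and E. Verbitskiy, \textit{A Wiener Lemma for the discrete Heisenberg group: Invertibility criteria and applications to algebraic dynamics}, arXiv:1603.08225.

\bibitem{Grig} R. I. Grigorchuk, \textit{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{48} (1984), 939--985.

\bibitem{Hul66} A. Hulanicki, \textit{On the spectral radius of hermitian elements in group algebras}, Pacific J. Math. \textbf{18} (1966), 277--287.

\bibitem{Hul70} A. Hulanicki, \textit{On symmetry of group algebras of discrete nilpotent groups}, Studia Math. \textbf{35} (1970), 207--219.

\bibitem{Hul72} A. Hulanicki, \textit{On the spectrum of convolution operators on groups with polynomial growth}, Invent. Math. \textbf{17} (1972), 135--142.

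\bibitem{Jenkins} J. W. Jenkins, \textit{Symmetry and nonsymmetry in the group algebras of discrete groups}, Pacific J. Math. \textbf{32} (1970), 131--145.

\bibitem{Kashin} B. S. Kashin, \textit{Diameters of some finite-dimensional sets and classes of smooth functions}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{41} (1977), 334--351.

\bibitem{Kesten} H. Kesten, \textit{Full Banach mean values on countable groups}, Math. Scand. \textbf{7} (1959), 146--156.

\bibitem{LP} H. Leptin and D. Poguntke, \textit{Symmetry and nonsymmetry for locally compact groups}, J. Funct. Anal. \textbf{33} (1979), 119--134.

\bibitem{Li} H. Li, \textit{Compact group automorphisms, addition formulas and Fuglede--Kadison determinants}, Ann. of Math. (2) \textbf{176} (2012), 303--347.

\bibitem{Ludwig} J. Ludwig, \textit{A class of symmetric and a class of Wiener group algebras}, J. Funct. Anal. \textbf{31} (1979), 187--194.

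\bibitem{Mantoiu} M. M\u{a}ntoiu, \textit{Symmetry and inverse closedness for some Banach $^\ast$-algebras associated to discrete groups}, Banach J. Math. Anal. \textbf{9} (2015), 289--310.

\bibitem{Nica} B. Nica, \textit{Relatively spectral morphisms and applications to K-theory}, J. Funct. Anal. \textbf{255} (2008), 3303--3328.

\bibitem{Omland} T. Omland, \textit{Discrete hermitian groups are FC-hypercentral}, arXiv:2610.40226.

\bibitem{Palma} R. Palma, \textit{On the growth of Hermitian groups}, Groups Geom. Dyn. \textbf{9} (2015), 29--53.

\bibitem{Poguntke} D. Poguntke, \textit{Rigidly symmetric $L^1$-group algebras}, Sem. Sophus Lie \textbf{2} (1992), 189--197.

\bibitem{SW} E. Samei and M. Wiersma, \textit{Quasi-Hermitian locally compact groups are amenable}, Adv. Math. \textbf{359} (2020), 106897.

\end{thebibliography}

\end{document}
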